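\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P_g}
\newcommand{\EE}{\mathbb E_g}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf The slope of the moduli space of curves tends to zero}

\vspace{20pt}
{\bf Abstract}
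\end{center}

We prove that the smallest slope of an effective divisor on $\Mb_g$ tends to $0$ as $g\to\infty$, and that it is at least $c/(\log g)^2$. The first statement comes from an asymptotic formula for the volume of the class $\kappa_1-t\delta$. After normalization, this volume is asymptotic to a signed sum of Witten--Kontsevich intersection numbers, and to the probability that a random hyperbolic surface has no closed geodesic shorter than $2\pi\sqrt t$. As an application, we find the large genus asymptotics of the canonical volume of the moduli space.

\section{Introduction}

Intersection numbers of $\psi$-classes can be computed in every genus. They obey the recursions of Witten and Kontsevich \cite{Wit91,Kon92}, and Eynard and Mitsios \cite{EM22} found a closed formula for them, which they proposed as a way to reach large genus. Their large genus behaviour, and that of the Weil--Petersson volumes built from them, is now well understood \cite{MZ15,Agg21,GYZ26,LX26,WLQ26}.

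We use large genus information to answer a question about the moduli space itself: how strongly can a modular form on $\Mb_g$ vanish along the boundary?

\subsection{Intersection numbers and effective divisors}

Let $g\ge4$ and $d=3g-3$. The rational Picard group of the stack $\Mb_g$ has a basis made of the Hodge class $\lambda$ and the boundary classes $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$. We set
\begin{equation}
\delta=\sum_i\delta_i,\qquad \kappa=\kappa_1=12\lambda-\delta .
\end{equation}
A simple closed curve $\gamma$ has \emph{type} $i(\gamma)=i$ if pinching it gives a point of $\delta_i$.

\begin{definition}[Slope and volume]
The slope of an effective divisor of class $a\lambda-\sum b_i\delta_i$, with $a,b_i>0$, is $a/\min b_i$. The slope $s_g$ of $\Mb_g$ is the infimum of these numbers. The volume of a $\mathbb Q$-divisor class $D$ is $\vol(D)=\limsup_{m\to\infty}d!\,h^0(mD)/m^d$.
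\end{definition}

Since $\kappa-t\delta=12\lambda-(1+t)\delta$, we have
\begin{equation}\label{eq:st}
s_g=\frac{12}{1+\tau_g},\qquad \tau_g=\sup\{t\in\mathbb Q:\ \text{a positive multiple of }\kappa-t\delta\text{ is effective}\}.
\end{equation}
The slope problem, which goes back to Harris and Morrison \cite{HMo90}, asks how $s_g$ behaves for large $g$, and first of all whether it stays bounded away from $0$.

The top intersection number $D^d$ is a finite combination of Witten--Kontsevich numbers. It equals $\vol(D)$ when $D$ is nef. But $\kappa-t\delta$ is not nef for $t>1/11$ \cite{CH88}, and then $D^d$ alone says nothing about the existence of sections.

\subsection{Main results}

\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $c,C>0$ such that, for all large $g$,
\begin{equation}
\frac{c}{(\log g)^2}\ \le\ s_g\ \le\ \frac{C}{(\log\log\log g)^2}.
\end{equation}
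In particular $\lim_{g\to\infty}s_g=0$.
\end{theorem}

For the upper bound we show that, in large genus, the intersection number does compute the volume far outside the nef cone. Let $\PP$ be the Weil--Petersson probability measure on $\M_g$, and let $\ell_\gamma$ be the hyperbolic length of $\gamma$.

\begin{theorem}[Volume formula]\label{thm:vol}
Let $D=\kappa-\sum t_i\delta_i$, where the $t_i$ are rational and
\[
0\le t_i\le T_g:=\bigl(\tfrac1{100}\log\log\log g\bigr)^2 .
\]
Let $\mathcal E$ be the event that $\ell_\gamma>2\pi\sqrt{t_{i(\gamma)}}$ for every simple closed geodesic $\gamma$. As $g\to\infty$, uniformly in the $t_i$,
\begin{equation}\label{eq:vol}
\frac{\vol(D)}{\kappa^d}=\frac{D^d}{\kappa^d}+O(g^{-1/4})=\PP(\mathcal E)+O(g^{-1/4}),
\qquad \frac{\vol(D)}{\kappa^d}\ge g^{-o(1)} .
\end{equation}
If $t_0=t$ is fixed and the other $t_i$ stay bounded, then
\begin{equation}\label{eq:limit}
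\lim_{g\to\infty}\frac{\vol(D)}{\kappa^d}=\exp\Bigl(-\int_0^{2\pi\sqrt t}\frac{\cosh x-1}{x}\,dx\Bigr).
\end{equation}
\end{theorem}

The canonical class is covered by this formula.

\begin{corollary}[Canonical volume]\label{cor:K}
The canonical class of any smooth projective model of the moduli space of genus $g$ curves has volume
\begin{equation}
(1+o(1))\,\exp\Bigl(-\int_0^{2\pi\sqrt{11/13}}\frac{\cosh x-1}{x}\,dx\Bigr)\Bigl(\frac{13}{12}\Bigr)^{3g-3}\int_{\Mb_g}\kappa_1^{3g-3}.
\end{equation}
\end{corollary}

The last integral is $d!\,(2\pi^2)^{-d}$ times the Weil--Petersson volume $V_g$. The asymptotics of $V_g$ is due to \cite{MZ15}, with the constant determined in \cite{LX26,WLQ26}.

\subsection{Previously known bounds}

We refer to \cite{CFM13} for a survey of the problem.

\begin{itemize}[wide]
\item \textbf{Explicit divisors.} Brill--Noether divisors have slope $6+12/(g+1)$ \cite{HMu82,EH87}. Harris and Morrison conjectured that this is the minimum, and counterexamples were found in \cite{FP05,Far09}. The slopes of these divisors are still greater than $6$. To our knowledge, no effective divisor of slope at most $6$ was known in any genus.

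\item \textbf{Moving curves.} Branched covers give lower bounds of order $1/g$ \cite{HMo90,Che10}. Pandharipande \cite{Pan12} obtained $s_g\ge60/(g+4)$ from descendent integrals. We know of no earlier bound of larger order. Schumacher and Trapani \cite{ST01} combined effective divisors with intersection numbers in the other direction, to estimate $V_g$.

\item \textbf{Abelian varieties.} The slope of $\mathcal A_g$ tends to $0$ by Tai's comparison of the number of modular forms with the number of vanishing conditions \cite{Tai82}. Lower bounds come from Siegel's maximum principle argument, see \cite{PY00}.
\end{itemize}

Our two proofs are inspired by these two arguments for $\mathcal A_g$. On $\Mb_g$ a plain count of vanishing conditions fails, because for large $t$ there are more conditions than sections. We replace it by Demailly's holomorphic Morse inequalities. The metric we use imitates a symplectic cut \cite{Ler95}; the relation between such cuts and sections vanishing along a divisor is studied in \cite{RS17}. We do not need the closed formula of \cite{EM22}: intersection numbers enter through Mirzakhani's volume polynomials.

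\section{Weil--Petersson geometry and Morse inequalities}

This section states the known results that we use. The letters $c,C$ denote absolute positive constants, which may change from line to line. A term $O_g(1)$ is bounded on $\M_g$ for each fixed $g$.

\subsection{Weil--Petersson geometry}

\subsubsection{The K\"ahler form}

A tangent vector to Teichm\"uller space at a hyperbolic surface $X$ is a harmonic Beltrami differential $\mu$, with norm $\|\mu\|^2=\int_X|\mu|^2dA$. Let $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We identify real $(1,1)$-forms with Hermitian forms, so that $dd^cu(\mu)=u_{s\bar s}$ on a holomorphic disc with $\partial_s=\mu$. Set
\begin{equation}
h(\mu)=\|\mu\|^2/\pi .
\end{equation}

\begin{theorem}[Wolpert \cite{Wol83,Wol85,Wol90}]\label{thm:wolpert}
The form $h$ is the curvature of a metric on $\kappa$ that is continuous on $\Mb_g$ and smooth on $\M_g$. If $\sigma_i$ is the canonical section of $\mathcal O(\delta_i)$, with any smooth metric, then
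\begin{equation}\label{eq:plumb}
\log\|\sigma_i\|^2=-\sum_{i(\gamma)=i,\ \ell_\gamma\le1}\frac{4\pi^2}{\ell_\gamma}+O_g(1).
\end{equation}
\end{theorem}

The second statement is the expansion $2\pi^2/\ell=\log(1/|q|)+O(1)$ at a node $zw=q$. We have $\PP=h^d/\kappa^d$, and we write $\EE$ for the expectation.

\subsubsection{Volumes and short geodesics}

Mirzakhani's polynomials are
\begin{equation}\label{eq:Vgn}
V_{g,n}(\ell_1,\dots,\ell_n)=\int_{\Mb_{g,n}}\exp\Bigl(2\pi^2\kappa_1+\frac12\sum_j\ell_j^2\psi_j\Bigr).
\end{equation}
Put $V_{g,n}=V_{g,n}(0)$ and $V_g=V_{g,0}$. A \emph{multicurve} is a set of pairwise disjoint simple closed geodesics. Its topological type is a stable graph $\Gamma$. Given numbers $L_i\ge0$, the integration formula \cite{Mir07} says that the expected number of multicurves of type $\Gamma$ whose components satisfy $\ell_\gamma\le L_{i(\gamma)}$ is
\begin{equation}\label{eq:MIF}
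\frac{1}{V_g\,|\Aut\Gamma|}\int_{0\le\ell_e\le L_{i(e)}}\ \prod_{v}V_{g_v,n_v}(\ell_v)\prod_e\ell_e\,d\ell_e .
\end{equation}
Here $v$ and $e$ run over vertices and edges, and $\ell_v$ lists the lengths of the half-edges at $v$.

Let $W_\chi=(4\pi^2)^\chi(\chi-1)!/\sqrt\chi$. For all stable $(g,n)$,
\begin{equation}\label{eq:Vbounds}
V_{g,n}(\ell)\le e^{\sum\ell_j/2}\,V_{g,n},\qquad V_{g,n}\le CW_{2g-2+n},\qquad V_g\ge cW_{2g-2}.
\end{equation}
The first bound is in \cite{Mir13}. The other two follow from the asymptotics of \cite{MZ15} for $n\le3$, together with $V_{g-1,n+4}\le V_{g,n+2}$ \cite{Mir13}.

\begin{theorem}\label{thm:random}
The following hold as $g\to\infty$.
\begin{enumerate}
\item \cite{MT22} Outside an event of probability $O(g^{-2/3}\log^2g)$, the primitive closed geodesics shorter than $\frac1{12}\log g$ are simple and lie in pairwise disjoint embedded collars of width at least $\frac1{12}\log g$.
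\item \cite{MP19} For fixed $L$, the probability that no closed geodesic has length at most $L$ tends to $\exp\bigl(-\int_0^L\frac{\cosh x-1}{x}dx\bigr)$.
\item \cite{Mir13} For fixed $L$, the probability that some separating simple closed geodesic has length at most $L$ tends to $0$.
\end{enumerate}
\end{theorem}

\subsubsection{Variation of length}

The annular cover of $X$ attached to a geodesic $\gamma$ of length $\ell$ is
\begin{equation}
A=\{z=x+iy:\ x\in\mathbb R/\ell\mathbb Z,\ 0<y<\pi\},\qquad\text{with metric }|dz|^2/\sin^2y .
\end{equation}
The geodesic is $y=\pi/2$, and the distance $r$ to it satisfies $\sin y=\sech r$. On $A$ we have $\mu=\sin^2y\,\overline{\varphi(z)}$ with $\varphi$ holomorphic. Let $G=2(2-\Delta)^{-1}$, where $\Delta\le0$ is the hyperbolic Laplacian. Gardiner's formula and the second variation formula of \cite{Wlf12,AS12} read
\begin{equation}\label{eq:hess}
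\partial\ell(\mu)=\frac12\int_\gamma\mu\,dx,\qquad
dd^c\ell(\mu)=\frac12\int_\gamma G\bigl(|\mu|^2\bigr)dx+\frac14\int_\gamma\bar\mu\,(1-\partial_x^2)^{-1}\mu\,dx .
\end{equation}

\subsection{Morse inequalities}

Demailly's inequalities \cite{Dem85} are stated for smooth metrics. We need the following extension, which is proved in appendix \ref{app:morse}.

\begin{proposition}\label{prop:morse}
Let $\theta_0$ be a smooth closed $(1,1)$-form on $\Mb_g$ representing a $\mathbb Q$-divisor class $D$. Let $u$ be a bounded smooth function on $\M_g$, and let $\theta=\theta_0+dd^cu$. Assume that $-Kh\le\theta\le Kh$ on $\M_g$ for some $K$. Set
\[
I_+=\int_{\{\theta>0\}}\theta^d,\qquad I_-=\int_{\M_g\setminus\{\theta>0\}}|\theta^d| .
\]
Then $\vol(D)\ge I_+-I_-$ and $|\vol(D)-D^d|\le I_-$.
\end{proposition}

\section{Proof of the main results}

To obtain the volume formula, we add to $h$ the $dd^c$ of a sum of functions of the short lengths. This gives a form $\theta$ in the class $D$. The form is positive as long as the short geodesics stay apart, which is the case on almost all surfaces of large genus. The main work is to bound $|\theta^d|$ on the remaining surfaces, without losing a factor exponential in the dimension. The lower bound on $s_g$ uses the same formulas with the opposite sign.

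\subsection{The forms $P_\gamma$ and $Q_\gamma$}

\begin{definition}
For a simple closed geodesic $\gamma$, set
\begin{equation}
P_\gamma(\mu)=|\partial\ell_\gamma(\mu)|^2/\ell_\gamma,\qquad Q_\gamma=dd^c(-1/\ell_\gamma).
\end{equation}
\end{definition}

The form $P_\gamma$ is semipositive of rank at most one, and $dd^c\ell_\gamma=\ell_\gamma^2Q_\gamma+2P_\gamma$. If $f'(\ell)=p(\ell)/\ell^2$, the chain rule gives
\begin{equation}\label{eq:chain}
dd^cf(\ell_\gamma)=p(\ell_\gamma)\,Q_\gamma+\frac{p'(\ell_\gamma)}{\ell_\gamma}\,P_\gamma .
\end{equation}
The next lemma is proved in appendix \ref{app:PQ}. Traces are taken with respect to $h$, and the constants do not depend on the genus.

\begin{lemma}[Properties of $P_\gamma$ and $Q_\gamma$]\label{lem:PQ}
~
\begin{enumerate}
\item $Q_\gamma\ge0$.
\item $\tr P_\gamma+\tr Q_\gamma\le C(1+\ell_\gamma)e^{\ell_\gamma/2}$.
\item If $\gamma_1,\dots,\gamma_n$ have disjoint embedded collars of half-width $1$, then $\sum_jP_{\gamma_j}\le h$.
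\item There is an absolute constant $C_0$ such that, if $\gamma$ is a shortest closed geodesic of $X$, then some $\mu\ne0$ satisfies
\[
h(\mu)\le2P_\gamma(\mu),\qquad Q_\gamma(\mu)\le C_0\,e^{-\ell_\gamma/2}P_\gamma(\mu).
\]
\end{enumerate}
\end{lemma}

Property (1) is known, and related Hessian estimates appear in \cite{Wol08}. Uniform gradient bounds for shortest geodesics appear in \cite{Wu19}. In (2) it is essential that we bound the trace, and not only the operator norm.

\subsection{Proof of the volume formula}

Let $g$ be large and set
\begin{equation}
R=\tfrac15\log\log\log g,\qquad\text{so that}\qquad 32\pi^2T_g\le R^2 .
\end{equation}
A simple closed geodesic is \emph{short} if its length is at most $R$. Let $N(X)$ be the number of short geodesics. The surface $X$ is \emph{good} if they have disjoint embedded collars of half-width $1$, and \emph{bad} otherwise. The following lemma is proved in appendix \ref{app:N}.

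\begin{lemma}\label{lem:N}
For each $g$, the function $N$ is bounded on $\M_g$. For each fixed $K>0$, we have $\EE\exp(Ke^RN)\le g^{o(1)}$.
\end{lemma}

By theorem \ref{thm:random}(1), $\PP(\mathrm{bad})\le g^{-2/3+o(1)}$. The Cauchy--Schwarz inequality then gives, for each fixed $K$,
\begin{equation}\label{eq:bad}
\EE\bigl[\exp(Ke^RN)\,\mathbf 1_{\rm bad}\bigr]\le g^{-1/3+o(1)} .
\end{equation}

We first evaluate the intersection number.

\begin{proposition}\label{prop:int}
Let $L_i=2\pi\sqrt{t_i}$. Then
\begin{equation}\label{eq:euler}
\frac{D^d}{\kappa^d}=\EE\sum_{\mathbf c}(-1)^{\#\mathbf c},
\end{equation}
where $\mathbf c$ runs over all multicurves, including the empty one, whose components satisfy $\ell_\gamma\le L_{i(\gamma)}$. Consequently $D^d/\kappa^d=\PP(\mathcal E)+O(g^{-1/4})$.
\end{proposition}

\begin{proof}
Let $\xi_\Gamma$ be the gluing map of a stable graph $\Gamma$. For an edge $e$, let $\Psi_e$ be the sum of the $\psi$-classes at its two ends. The boundary has normal crossings, and the branch $e$ has normal class $-\Psi_e$. Since $2\pi^2t_i=L_i^2/2$, the excess intersection formula gives
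\begin{equation}
\exp\Bigl(-2\pi^2\sum_it_i\delta_i\Bigr)=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_e\frac{e^{L_{i(e)}^2\Psi_e/2}-1}{-\Psi_e}.
\end{equation}
The factor attached to $e$ equals $-\int_0^{L_{i(e)}}e^{\ell^2\Psi_e/2}\,\ell\,d\ell$. Multiply by $e^{2\pi^2\kappa}$, integrate over $\Mb_g$, and divide by $V_g$. The left side becomes $D^d/\kappa^d$. The pullback $\xi_\Gamma^*\kappa$ is the sum of the classes $\kappa_1$ of the vertices. So by \eqref{eq:Vgn} the term $\Gamma$ becomes $(-1)^{\#\text{edges}}$ times \eqref{eq:MIF}. This proves \eqref{eq:euler}.

We have $L_i\le R$. On a good surface the geodesics involved are therefore pairwise disjoint, and the sum over $\mathbf c$ equals $\mathbf 1_{\mathcal E}$. On a bad surface its modulus is at most $2^N$. We conclude by \eqref{eq:bad}.
\end{proof}

Next we build the form $\theta$. Fix a smooth nonincreasing function $p_*$ on $[0,\infty)$ with
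\[
p_*(0)=\tfrac18,\qquad p_*=0\text{ on }[1,\infty),\qquad |p_*'(x)|\le x/2 .
\]
It exists because $\int_0^1\frac x2\,dx=\frac14>\frac18$.

\begin{definition}
Set $p_i(\ell)=32\pi^2t_i\,p_*(\ell/R)$ and $f_i(\ell)=-\int_\ell^\infty p_i(x)x^{-2}dx$. Define
\begin{equation}
\Phi=\sum_{\gamma\ \mathrm{simple}}f_{i(\gamma)}(\ell_\gamma),\qquad \theta=h+dd^c\Phi .
\end{equation}
\end{definition}

Only short geodesics contribute to $\Phi$. The sum is thus locally finite, and $\Phi$ is smooth on $\M_g$. Moreover
\begin{equation}\label{eq:p}
0\le p_i\le R^2,\qquad -\ell/2\le p_i'(\ell)\le0,\qquad f_i(\ell)=-4\pi^2t_i/\ell+O_g(1).
\end{equation}

\begin{proposition}\label{prop:theta}
The form $\theta$ satisfies the hypotheses of proposition \ref{prop:morse} for the class $D$. On all of $\M_g$,
\begin{equation}\label{eq:det}
|\theta^d|\le\exp(Ce^RN)\,h^d .
\end{equation}
At a good surface, $\theta>0$ and $\theta^d\ge2^{-N}h^d$.
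\end{proposition}

\begin{proof}
By \eqref{eq:chain}, \eqref{eq:p} and lemma \ref{lem:PQ}(1,2), each short geodesic contributes to $dd^c\Phi$ a Hermitian form of trace norm at most
\[
R^2\tr Q_\gamma+\tfrac12\tr P_\gamma\le Ce^R .
\]
So $dd^c\Phi$ has trace norm at most $Ce^RN$. The inequality $|\det(1+B)|\le e^{\|B\|_1}$ gives \eqref{eq:det}. Since $N$ is bounded, we also get $-Kh\le\theta\le Kh$ for some $K$ depending on $g$.

By \eqref{eq:plumb}, \eqref{eq:p} and the boundedness of $N$, the function $\Phi-\sum t_i\log\|\sigma_i\|^2$ is bounded. On $\M_g$, the form $-dd^c\log\|\sigma_i\|^2$ agrees with a smooth representative of $\delta_i$. By theorem \ref{thm:wolpert}, $h$ differs from a smooth representative of $\kappa$ by $dd^c$ of a bounded function. Hence $\theta=\theta_0+dd^cu$, with $\theta_0$ smooth in the class $D$ and $u$ bounded.

Finally, \eqref{eq:chain}, \eqref{eq:p} and $Q_\gamma\ge0$ give
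\[
\theta\ge h-\tfrac12\sum_{\gamma\ \rm short}P_\gamma .
\]
At a good surface the subtracted form is at most $h/2$ by lemma \ref{lem:PQ}(3), and its rank is at most $N$. The last claim follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:vol}]
Apply proposition \ref{prop:morse} to $\theta$. The set where $\theta$ is not positive consists of bad surfaces. So \eqref{eq:det} and \eqref{eq:bad} give
\[
I_-/\kappa^d\le g^{-1/3+o(1)} .
\]
Together with proposition \ref{prop:int}, this proves the two equalities in \eqref{eq:vol}. By Cauchy--Schwarz and lemma \ref{lem:N},
\[
\frac{I_+}{\kappa^d}\ge\EE\bigl[2^{-N}\mathbf 1_{\rm good}\bigr]\ge\frac{\PP(\mathrm{good})^2}{\EE\,2^N}\ge g^{-o(1)} .
\]
Thus $\vol(D)\ge I_+-I_-\ge g^{-o(1)}\kappa^d$. The limit \eqref{eq:limit} follows from theorem \ref{thm:random}(2,3), since a shortest closed geodesic is simple.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:K}]
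For $g\ge4$, pluricanonical forms on the regular part of the coarse moduli space extend to any resolution \cite{HMu82}. The canonical class of the coarse space is
\[
13\lambda-2\delta-\delta_1=\tfrac{13}{12}\bigl(\kappa-\tfrac{11}{13}\delta-\tfrac{12}{13}\delta_1\bigr).
\]
Apply \eqref{eq:limit} with $t=11/13$.
\end{proof}

\subsection{Proof of the main theorem}

By theorem \ref{thm:vol}, for large $g$ the class $\kappa-t\delta$ has positive volume for every rational $t\in[0,T_g]$. Hence $\tau_g\ge T_g$, and \eqref{eq:st} gives the upper bound of theorem \ref{thm:main}.

Let $\sys(X)$ be the length of a shortest closed geodesic of $X$. We always have $\sys(X)<2\log(4g)$ \cite[lemma 5.2.1]{Bus92}. The lower bound therefore follows from \eqref{eq:st} and the next statement.

\begin{theorem}\label{thm:lower}
If $\sys<S$ on $\M_g$, then $\tau_g\le CS^2$.
\end{theorem}

\begin{proof}
With $C_0$ as in lemma \ref{lem:PQ}(4), define on $(0,S]$
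\begin{equation}
p(\ell)=3\int_\ell^Sx\exp\Bigl(C_0\int_\ell^xve^{-v/2}dv\Bigr)dx,\qquad F(\ell)=\int_\ell^S\frac{p(x)}{x^2}\,dx .
\end{equation}
Then $p'=-3\ell-C_0\ell e^{-\ell/2}p$, and $0\le p\le\bar p:=\frac32e^{4C_0}S^2$. The function $F$ is decreasing, and $F(\ell)\le\bar p/\ell$.

Suppose that a multiple of $\kappa-t\delta$ is effective, with $4\pi^2t>\bar p$. Then for some $m$ there is a nonzero section $\sigma$ of $m\kappa$ divisible by $\prod\sigma_i^{mt}$. Put $\phi=\frac1m\log\|\sigma\|^2$, using Wolpert's metric. We have $dd^c\phi=-h$ away from the zeros of $\sigma$, and by \eqref{eq:plumb}
\[
\phi\le-4\pi^2t/\sys+O_g(1).
\]
So $\phi+F(\sys)$ tends to $-\infty$ as $\sys\to0$. By Mumford's compactness theorem it attains its maximum at a surface $X$, and $\sigma(X)\ne0$.

Let $\gamma$ be a shortest geodesic of $X$. Near $X$ in Teichm\"uller space we have $F(\ell_\gamma)\le F(\sys)$, with equality at $X$. Hence the smooth function $\phi+F(\ell_\gamma)$ has a local maximum at $X$, and $dd^cF(\ell_\gamma)\le h$ there. But for the vector $\mu$ of lemma \ref{lem:PQ}(4), formula \eqref{eq:chain} gives, with $\ell=\ell_\gamma$,
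\[
dd^cF(\ell_\gamma)(\mu)=-pQ_\gamma(\mu)-\frac{p'}{\ell}P_\gamma(\mu)\ \ge\ 3P_\gamma(\mu)\ \ge\ \tfrac32h(\mu).
\]
This is a contradiction. Therefore $4\pi^2\tau_g\le\bar p$.
\end{proof}

\section{Conclusion}

In large genus, the volume of $\kappa-t\delta$ is computed by intersection numbers, and it is governed by the distribution of the hyperbolic systole. As a result $s_g\to0$. No family of moving curves, and no choice of descendent integrals, can give a positive lower bound on $s_g$ that is independent of the genus.

The proof does not exhibit any divisor. For slope $6$, that is $t=1$, the limit \eqref{eq:limit} is about $e^{-51}$, so the sections we find form a very small fraction of all sections. We do not determine the first genus with $s_g<6$.

We also do not determine the rate of decay. The triple logarithm comes from our crude treatment of clusters of short geodesics. The largest systole in genus $g$ has order $\log g$, so theorems \ref{thm:vol} and \ref{thm:lower} suggest that $s_g$ has order $(\log g)^{-2}$. We leave this as a conjecture.

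\appendix

\section{Morse inequalities with bounded potentials}\label{app:morse}

We prove proposition \ref{prop:morse}. Pull everything back to a smooth projective finite cover $Y\to\Mb_g$ that is \'etale over $\M_g$ \cite{Loo94}. Volumes and integrals are multiplied by the degree. Let $Z\subset Y$ be the preimage of the boundary.

Suppose first that $\theta$ is smooth on $Y$. Let $I_q$ be the integral of $|\theta^d|$ over the set where $\theta$ has exactly $q$ negative eigenvalues. Demailly's inequalities give $I_0-I_1\le\vol(D)\le I_0$, while $D^d=\sum(-1)^qI_q$. Both claims follow.

In general, write $h=h_0+dd^cv$ with $h_0$ smooth and $v$ bounded. Choose a K\"ahler form $\eta$ such that $\alpha_0=\theta_0+Kh_0+\eta$ and $\beta_0=Kh_0+\eta$ are K\"ahler. Then $\theta=\alpha-\beta$, where
\[
\alpha=\alpha_0+dd^c(u+Kv)\ge0,\qquad \beta=\beta_0+dd^c(Kv)\ge0\qquad\text{on }Y\setminus Z .
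\]
These potentials are bounded, so they extend across $Z$ as quasi-plurisubharmonic functions. Their Monge--Amp\`ere measures put no mass on $Z$ \cite{BT82}. Hence
\begin{equation}\label{eq:mass}
\int_{Y\setminus Z}(\alpha+\beta)^d=\int_Y(\alpha_0+\beta_0)^d .
\end{equation}

Let $\rho$ be a small positive multiple of $\log\|\sigma_Z\|^2$, so that $\alpha_0+dd^c\rho\ge0$. With $\widetilde\max$ a regularized maximum, set
\[
\alpha_j=\alpha_0+dd^c\,\widetilde\max\Bigl(\bigl(1-\tfrac1j\bigr)(u+Kv)+\tfrac1j\rho,\ -j\Bigr).
\]
This form is smooth and semipositive on $Y$, and $\alpha_j\to\alpha$ locally uniformly on $Y\setminus Z$. Define $\beta_j$ in the same way. Then $\theta_j=\alpha_j-\beta_j$ is a smooth representative of $D$, and $|\theta_j^d|\le(\alpha_j+\beta_j)^d$.

The measures $(\alpha_j+\beta_j)^d$ all have total mass \eqref{eq:mass}, and they converge locally uniformly on $Y\setminus Z$ to $(\alpha+\beta)^d$. So their mass outside a large compact subset of $Y\setminus Z$ is small for all large $j$. The integrands of $I_\pm$ depend continuously on the form. Thus $I_\pm(\theta_j)\to I_\pm(\theta)$, and the smooth case gives the result. \qed

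\section{Properties of $P_\gamma$ and $Q_\gamma$}\label{app:PQ}

We prove lemma \ref{lem:PQ}. Write $\ell=\ell_\gamma$. On the annulus $A$, expand
\[
\varphi=\sum_{n\in\mathbb Z}a_ne^{2\pi inz/\ell},\qquad \mu=\bar a_0\sin^2y+\mu^\perp .
\]
By \eqref{eq:hess}, $P_\gamma(\mu)=\ell|a_0|^2/4$.

\paragraph{Property (1).} On functions of $y$ we have $\Delta=\sin^2y\,\partial_y^2$. The equation $\Delta u=2u$ has the solution $1-y\cot y$ and its mirror image. Forming the Green function from them, we get for bounded $f$
\[
\int_\gamma Gf\,dx=\int_A\mathsf k(y)f\,dx\,dy,\qquad \mathsf k(y)=\mathsf k(\pi-y)=\frac{2(1-y\cot y)}{\pi\sin^2y}\quad(y\le\pi/2),
\]
and $0<\mathsf k\le1$. Also $G(\sin^4y)=\frac12\sin^2y$. The Fourier modes are orthogonal in both terms of \eqref{eq:hess}, and the mode $n=0$ contributes $\ell|a_0|^2/2=2P_\gamma(\mu)$. Therefore
\[
\ell^2Q_\gamma(\mu)=\frac12\int_A\mathsf k\,|\mu^\perp|^2dx\,dy+\frac14\int_\gamma\overline{\mu^\perp}\,(1-\partial_x^2)^{-1}\mu^\perp dx\ \ge\ 0 .
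\]
The function $y\mapsto\int|\varphi-a_0|^2dx$ is convex, so its value at $\pi/2$ is at most its mean on $[\pi/4,3\pi/4]$. This bounds the second term and gives
\begin{equation}\label{eq:Qup}
\ell^2Q_\gamma(\mu)\le C\int_A|\mu^\perp|^2dx\,dy .
\end{equation}

\paragraph{A weight function.} By the collar theorem \cite[chapter 4]{Bus92}, the geodesics $\beta$ of length at most $1$ have disjoint embedded collars $\{\sinh r\,\sinh(\ell_\beta/2)<1\}$. Outside these collars the injectivity radius is at least $1/2$. On the collar of $\beta$ put $v=1/(\ell_\beta\cosh r)$. There $\inj$ is comparable to $1/v$, and
\[
\Delta v=-v\sech^2r\le0,\qquad |\nabla v|\le v,\qquad v\le\tfrac12\ \text{ on the boundary of the collar}.
\]
Fix a smooth convex function $\Xi$ with $\Xi=0$ on $(-\infty,1]$ and $\Xi'=1$ on $[2,\infty)$. Set $\m=1+\Xi(v)$ on the collars and $\m=1$ elsewhere. Then $\m$ is smooth, $\Delta\m\le2C_1$ for an absolute constant $C_1$, and $\inj\ge c/\m$. Since $(2-\Delta)(\m+C_1)\ge2\m$, the maximum principle gives
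\begin{equation}\label{eq:Gm}
G\m\le C\m .
\end{equation}
A simple closed geodesic $\gamma$ with $\ell_\gamma>1$ is not contained in any of the collars. From $|\nabla v|\le v$ we obtain
\begin{equation}\label{eq:depth}
\m\le Ce^{\ell_\gamma/2}\quad\text{on }\gamma,\qquad\text{if }\ell_\gamma>1 .
\end{equation}
Let $(\mu_j)$ be an $h$-orthonormal basis and $B=\sum|\mu_j|^2$. Then
\begin{equation}\label{eq:B}
B(z)=\sup_{h(\mu)=1}|\mu(z)|^2\le C\m(z).
\end{equation}
This is the mean value inequality on a unit ball of the universal cover, which covers each point of $X$ at most $C\m(z)$ times; see also \cite{BW21}.

\paragraph{Property (2).} If $\ell>1$, then \eqref{eq:hess} and \eqref{eq:Gm}--\eqref{eq:B} give
\[
\ell^2\tr Q_\gamma+2\tr P_\gamma\le\int_\gamma(GB+B)\,dx\le C\ell e^{\ell/2}.
\]

Now let $\ell\le1$. Then $\m\le C/\ell$ on $\gamma$, so $\tr P_\gamma\le\frac14\int_\gamma B\,dx\le C$. Put
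\[
M(y)=\sum_j\int_0^\ell|\mu_j^\perp|^2dx\le\int_0^\ell B\,dx .
\]
By \eqref{eq:Qup}, it suffices to show that $\int_0^\pi M\,dy\le C\ell^2$.

The circles $y=\ell$ and $y=\pi-\ell$ lie in the collar of $\gamma$, and $\m=1$ on them. So $M\le C\ell$ at these two values of $y$. We have $M(y)/\sin^4y=\sum_{n\ne0}c_ne^{-4\pi ny/\ell}$ with $c_n\ge0$. Treating $n>0$ and $n<0$ separately, we find for $\ell\le y\le\pi-\ell$
\[
M(y)\le C\ell\,\frac{\sin^4y}{\sin^4\ell}\Bigl(e^{-4\pi(y-\ell)/\ell}+e^{-4\pi(\pi-\ell-y)/\ell}\Bigr).
\]
The integral over this range is at most $C\ell^2$.

For the range $0<y<\ell$, work on the universal cover. The kernel of $G$ at distance $\varrho$ is at least $ce^{-2\varrho}$. The distance from $i\ell$ to a point $x+iy$ of the square $(0,\ell)^2$ is at most $\log(\ell/y)+C$. The area form is at least $dx\,dy/y^2$. So by \eqref{eq:Gm},
\[
\int_0^\ell\!\!\int_0^\ell\m\,dx\,dy\le C\ell^2\,(G\m)(i\ell)\le C\ell^2 .
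\]
By \eqref{eq:B} this bounds $\int_0^\ell M\,dy$. The range $y>\pi-\ell$ is symmetric.

\paragraph{Property (3).} On an embedded collar of half-width $1$, the orthogonality of the modes gives
\[
\int_{\rm collar}|\mu|^2dA\ge\ell|a_0|^2\int_{-1}^1\sech^3r\,dr\ge\ell|a_0|^2=4P_\gamma(\mu).
\]
Summing over disjoint collars, we get $\sum_jP_{\gamma_j}\le\frac\pi4h\le h$.

\paragraph{Property (4).} Let $2w$ be the least distance between two distinct lifts of $\gamma$ to the universal cover. Project their common perpendicular to $X$, and close it up along the shorter arc of $\gamma$. This gives a noncontractible loop of length at most $2w+\ell/2$. Since $\gamma$ is shortest, $w\ge\ell/4$. The collar theorem also gives $\sinh w\,\sinh(\ell/2)\ge1$. Hence
\begin{equation}\label{eq:w}
w\ge c,\qquad e^{-2w}\le C\ell^2e^{-\ell/2}.
\end{equation}

For each lift $\tilde\gamma$, let $\mu_{\tilde\gamma}$ be the harmonic Beltrami differential equal to $\sin^2y$ in the strip coordinates of $\tilde\gamma$. Its modulus is $\sech^2$ of the distance to $\tilde\gamma$. Take $\mu=\sum_{\tilde\gamma}\mu_{\tilde\gamma}$. The Weil--Petersson gradient of $\ell$ is $\frac2\pi\mu$, and unfolding gives $\|\mu\|^2=\frac\pi2\ell a_0$. Riera's formula \cite{Rie05} implies $\|\nabla\ell\|^2\ge\frac2\pi\ell$ for a simple geodesic, that is $a_0\ge1$. So
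\[
h(\mu)=\tfrac12\ell a_0\le2P_\gamma(\mu),\qquad P_\gamma(\mu)\ge\ell/4 .
\]

Since $w\ge c$, an area count shows that at most $Ce^\varrho$ lifts pass within distance $\varrho$ of a given point. So the lifts at distance at least $\varrho$ contribute at most $Ce^{-\varrho}$ to $|\mu|$. At a point of $A$ at distance $r$ from the core, all other lifts are at distance at least $2w-r$. Therefore
\[
|\mu-\sin^2y|\le C\min(1,e^{r-2w}).
\]
The part of $\mu-\sin^2y$ with $n\ne0$ is $\mu^\perp$, and $|dy|\le2e^{-r}dr$. So \eqref{eq:Qup} gives $\ell^2Q_\gamma(\mu)\le C\ell e^{-2w}$. By \eqref{eq:w},
\[
Q_\gamma(\mu)\le C\ell e^{-\ell/2}\le C_0e^{-\ell/2}P_\gamma(\mu).\qquad\qed
\]

\section{The number of short geodesics}\label{app:N}

We prove lemma \ref{lem:N}. Let $\nu(X)\le3g-3$ be the largest number of pairwise disjoint short geodesics.

\paragraph{Reduction to disjoint geodesics.} Take a disjoint family of size $\nu$. Every other short geodesic crosses some member $\gamma$ of the family. If $\gamma$ is crossed at all, fix one crossing point $z$ on it. One of the two geodesics through $z$ is longer than $1$, so \eqref{eq:depth} gives $\inj(z)\ge ce^{-R/2}$.

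Each short geodesic crossing $\gamma$ is freely homotopic to a loop at $z$ of length at most $2R$. Comparing areas of balls in the universal cover, there are at most $Ce^{2R}e^R$ homotopy classes of such loops. Hence
\begin{equation}\label{eq:Nnu}
N\le Ce^{3R}\,\nu .
\end{equation}
In particular $N$ is bounded on $\M_g$.

\paragraph{The tail of $\nu$.} We claim that for all $k\ge1$,
\begin{equation}\label{eq:tail}
\PP(\nu\ge k)\le(Ce^{2R})^k\,k^{-k/10}.
\end{equation}
Consider a multicurve with $k$ short components. Its stable graph has $v$ vertices and first Betti number $j=k-v+1$. There are two cases.

If $j\ge k/10$, the multicurve contains a nonseparating multicurve with $j_0=\lceil k/10\rceil$ components. By \eqref{eq:MIF} and \eqref{eq:Vbounds}, the expected number of these is at most $C(R^2e^R)^{j_0}/j_0!$. This is bounded by the right side of \eqref{eq:tail}.

If $j<k/10$, then $v-1>9k/10$. The graph is a plane tree with $j$ edges added, so there are at most $4^vv^{2j}\le C^kk^{k/5}$ possible graphs. The genera of the vertices are determined by the numbers $\chi_a=2g_a-2+n_a\ge1$, whose sum is $2g-2$. The inequality $\sum_{a=0}^na!\,(n-a)!\le3\,n!$ gives by induction
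\[
\sum_{\chi_1+\dots+\chi_v=2g-2}\ \prod_a(\chi_a-1)!\le3^v(2g-2-v)!\,.
\]
Also $\prod_a\chi_a\ge(2g-2)/v$. So for a fixed graph, \eqref{eq:Vbounds} gives
\[
\frac1{V_g}\sum_{\chi}\prod_aV_{g_a,n_a}\le C^k\,\frac{(2g-2-v)!}{(2g-3)!}\le\frac{C^k}{(v-1)!}\le C^kk^{-9k/10}.
\]
The integration over the lengths in \eqref{eq:MIF} contributes at most $(R^2e^R)^k$. The expected number of multicurves in this case is thus at most $(Ce^{2R})^kk^{-7k/10}$. This proves \eqref{eq:tail}.

\paragraph{The exponential moment.} For $b\ge1$ we have $1+\sum_{k\ge1}b^kk^{-k/10}\le\exp(Cb^{10})$. With \eqref{eq:Nnu} and \eqref{eq:tail}, this gives
\[
\EE\exp(Ke^RN)\le\exp\exp\bigl(C(K+1)e^{4R}\bigr).
\]
Since $e^{4R}=(\log\log g)^{4/5}$, the right side is $g^{o(1)}$. \qed

\end{document}
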